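\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Ass}[Th]{Assumption}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\A}{\mathcal A}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title[Prescribed global dynamics and the constrained degree]{Prescribed global dynamics of a predator--prey system and completeness of the constrained degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the long-time behavior of all positive solutions of the diffusive Lotka--Volterra predator--prey system, with constant coefficients and Dirichlet conditions, can be prescribed. Given a vector field pointing into a ball of any dimension, there are coefficients and a smooth domain in $\R^N$, $N\ge2$, for which every positive solution is asymptotic to an orbit of an embedded, arbitrarily small perturbation of this field. Consequently the count supplied by the degree on the positive cone is the only restriction on the number and the Morse indices of hyperbolic positive steady states.
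\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{pp}
\left\{\begin{array}{ll}
u_t=d_1\big(\Delta u+u(\lambda-u-bv)\big)&\text{in }\Omega,\\
v_t=d_2\big(\Delta v+v(\mu+cu-v)\big)&\text{in }\Omega,\\
u=v=0&\text{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain and $d_1,d_2,b,c>0$, $\lambda,\mu\in\R$ are constants. This is the classical diffusive Lotka--Volterra model of a prey $u$ and a predator $v$. A steady state with both components positive is called a \emph{coexistence state}. The stationary problem is a basic instance of the constrained equation $Aw=F(w)$, $w\in K$, for which Kryszewski and Maciejewski \cite{KM} constructed a degree. Here $K$ is the cone of nonnegative functions, and the reaction term is tangent to $K$ but does not map $K$ into itself.

A degree shows that steady states exist and counts them with signs. For \eqref{pp} the count goes back to Dancer \cite{D}, who used the fixed point index on the cone; see also \cite{BB,Li}. If there are exactly $k\ge1$ coexistence states, all hyperbolic, then their Morse indices $\nu_j$ satisfy
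\begin{equation}\label{count}
(-1)^{\nu_1}+\dots+(-1)^{\nu_k}=1.
\end{equation}
One would like to know what this count leaves out: how many states there are, which are stable, and whether they govern the evolution.

There were good reasons to expect that little is left out. Under Neumann conditions every positive solution converges to a constant \cite{Le}. Under Dirichlet conditions there is at most one coexistence state on an interval \cite{LP}, and at most one radial coexistence state on a ball \cite{DLO}. For $N\ge2$ the recent account \cite{LM} describes even the uniqueness problem as largely open, and the multiplicity results of \cite{KLM,LM2} depend on a saturation term absent from \eqref{pp}. As to the evolution, permanence criteria are available \cite{CCH}. They provide an attractor but do not describe it.

We show that for $N\ge2$ this attractor is essentially arbitrary. Let $g$ be a smooth vector field pointing into the unit ball of $\R^n$, and fix $b,d_1,d_2$. According to Theorem \ref{main}, for suitable $\Omega,\lambda,\mu,c$ a field $\tilde g$, as close to $g$ in $C^r$ as we wish, embeds into \eqref{pp} in such a way that \emph{every} positive solution is asymptotic to an orbit of $\tilde g$. Because this description is global, it determines the whole set of coexistence states. It yields the converse of \eqref{count}: every list $\nu_1,\dots,\nu_k$ satisfying \eqref{count} is the complete list of Morse indices for some system \eqref{pp} (Theorem \ref{degree}).

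The realization of vector fields in parabolic equations was initiated by Pol\'a\v cik \cite{P}. Dancer and Pol\'a\v cik \cite{DP} used the domain as one of the parameters, and Vakulenko \cite{V} treated systems of two equations. For ordinary differential equations of population dynamics see \cite{S,KV}. In these works one is free to choose the nonlinearity, some $x$-dependent terms or the number of species, and the conclusion usually concerns only a neighborhood of an invariant manifold. In \eqref{pp} we may choose only a domain and three numbers, and we have to control all positive solutions.

The idea is as follows. Small holes divide the domain into weakly connected chambers, which turns \eqref{pp} into a patch system on a square grid (for related uses of graphs and thin connections see \cite{CV,HV}). Although both species move by the same operator, for large $c$ we can make the prey mix along the rows and the predator along the columns. Each column then acts as a separate species. It feeds where its profile is concentrated in $L^2$, but it depletes the prey according to its profile in $L^1$. This discrepancy produces an arbitrary competition matrix. Finally, a layered network of competitors approximates $g$, in the spirit of the neural network constructions used by Vakulenko.

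Section 2 collects the tools. Section 3 contains the construction and the main theorem, and Section 4 the consequences for steady states.

\section{Preliminaries}

\noindent{\sc Notation:} The letters $C$ and $\kappa$ denote large and small positive constants, independent of the small parameter under consideration. Vectors are multiplied componentwise and identified with diagonal matrices. For a positive vector $m$ we put $\la y,y'\ra_m=\sum m_iy_iy_i'$. A matrix $T$ is \emph{quasi-nonnegative} if its off-diagonal entries are nonnegative, and $s(T)$ is the largest real part of its eigenvalues. Functions on subdomains are extended by zero. Two elementary facts will be used often.

(a) If $T$ is irreducible and quasi-nonnegative, then $e^T$ has positive entries, and $y'\ge (T-C)y$ implies $y(t)\ge e^{-C}e^Ty(t-1)$. So for $y\ge0$ defined on $\R$, a lower bound for $|y|$ gives one for each component.

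(b) A bounded $C^1$ function on $\R$ approaches its supremum, and its infimum, along a sequence on which its derivative tends to $0$. We refer to this as the maximum principle.

\medskip
\noindent{\sc Attractors:} A solution is \emph{entire} if it is defined for all $t\in\R$. For a vector field $g$ on an open set $O\subset\R^n$, let $\A(g)$ be the union of the entire orbits that are relatively compact in $O$. Let $\Inv(g,U)$ be the union of the entire orbits contained in $U$.

We consider \eqref{pp} in $C_0(\Omega)^2$ with the supremum norm. A solution is \emph{positive} if both initial components are nonnegative and nonzero. By comparison and parabolic smoothing, such a solution has a relatively compact forward orbit. The \emph{coexistence attractor} $\A$ is the union of the bounded positive entire orbits with $\inf_t\|u\|_\infty>0$ and $\inf_t\|v\|_\infty>0$. It contains all coexistence states. We call \eqref{pp} \emph{persistent} if $\A$ contains the $\omega$-limit set of every positive solution. The \emph{Morse index} of a hyperbolic equilibrium is the dimension of its unstable subspace.

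\begin{Lem}\label{log}
Let $T$ be irreducible, quasi-nonnegative and self-adjoint for $\la\cdot,\cdot\ra_m$, with $T\psi=\sigma\psi$, $\psi>0$, $\sigma>0$. Let $G\ge0$ have a positive diagonal. For $g(y)=Ty-y\,Gy$ on the open positive orthant, $\A(g)$ is compact. On it $\kappa\le|y|\le C$, with constants depending only on $m,\psi,\sigma$, $\min G_{ii}$ and $\max G_{ij}$.
\end{Lem}

\begin{proof}
The function $I=\la y,\psi\ra_m$ satisfies $(\sigma-CI)I\le I'\le(\sigma-\kappa I)I$. Apply (b) and then (a).
\end{proof}

\noindent{\sc Slow manifolds:} Let $r\ge2$. A \emph{reduction} of an evolution equation to a $C^r$ field $g$ on an open set $U\subset\R^n$ consists of a $C^r$ embedding $\Phi$ of $U$ into the phase space and a number $\tau>0$ such that:
\begin{enumerate}
\item[$(R_1)$] $\Phi(x(\tau t))$ is a solution whenever $x'=g(x)$;
\item[$(R_2)$] every solution converging to a compact subset of $\Phi(U)$ is asymptotic, as $t\to\infty$, to a solution of this form;
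\item[$(R_3)$] $\Phi$ takes hyperbolic zeros to hyperbolic equilibria of the same Morse index, and asymptotically stable compact invariant sets to asymptotically stable sets.
\end{enumerate}
Reductions can be composed, and restricted to open subsets.

Consider, for $x$ in an open set $O\subset\R^n$ and $z$ in a Banach space $Z_\eps$, the systems
\begin{equation}\label{sf}
x'=f_\eps(x,z),\qquad \eps z'=\big(S_\eps+\Gamma(x)\big)z+R_\eps(x,z).
\end{equation}
Here $S_\eps$ generates a $C_0$ semigroup. Either $\Gamma=0$, or $Z_\eps$ is a fixed Euclidean space and $\Gamma$ is a smooth matrix function. We call \eqref{sf} a \emph{slow--fast family with limit $g$} if for every compact $K\subset O$ there is $\rho>0$ such that, as $\eps\to0$:
\begin{enumerate}
\item[$(S_1)$] for all continuous paths $x(\cdot)$ in $K$, the evolution operator of $z'=(S_\eps+\Gamma(x(t)))z$ has norm at most $Ce^{-\kappa(t-s)}$;
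\item[$(S_2)$] the system is defined near $K\times\{\|z\|\le\rho\}$; in the $C^{r+1}$ norm on this set $f_\eps$ is bounded and $R_\eps\to0$; and $f_\eps(\cdot,0)\to g$ in $C^r(K)$.
\end{enumerate}
We allow $Z_\eps=\{0\}$, which covers ordinary convergence of vector fields. The next lemma is classical (comp.\ \cite{F} and \cite[Ch.~6]{H}). We include a proof because our spaces depend on $\eps$.

\begin{Lem}\label{slow}
Let $U$ be open, with $\overline U$ in the interior of a compact set $K\subset O$. For small $\eps$ there are maps $h_\eps$, tending to $0$ in $C^r(U,Z_\eps)$, such that $x\mapsto(x,h_\eps(x))$ is a reduction of \eqref{sf} to $g_\eps=f_\eps(\cdot,h_\eps(\cdot))$. Moreover $g_\eps\to g$ in $C^r(U)$, and every entire orbit in $U\times\{\|z\|<\rho\}$ lies on the graph of $h_\eps$.
\end{Lem}

\begin{proof}
We drop the index $\eps$ and multiply $f$ and $R$ by a cut-off in $x$, supported inside $K$ and equal to $1$ on $U$. Put $\delta=\|R\|_{C^{r+1}}$. For $\|h\|_{C^{r+1}}\le\rho/2$ let $x_\xi$ solve $x'=f(x,h(x))$, $x(0)=\xi$. Let $\mathcal U_\xi$ be the evolution operator in $(S_1)$ along $s\mapsto x_\xi(\eps s)$, and define
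$$(\mathcal Th)(\xi)=\int_{-\infty}^0\mathcal U_\xi(0,s)\,R\big(x_\xi(\eps s),h(x_\xi(\eps s))\big)\,ds.$$
The $\xi$-derivatives of $x_\xi(t)$ of orders $1,\dots,r+1$ are at most $Ce^{C|t|}$. So is its Lipschitz constant with respect to $h$ in the supremum norm. By Duhamel's formula, the corresponding quantities for the integrand are at most $C\delta(1+|s|)^{r+1}e^{(C\eps-\kappa)|s|}$. Hence for small $\eps$ we have $\|\mathcal Th\|_{C^{r+1}}\le C\delta$, and $\mathcal T$ is a contraction in the supremum norm. By interpolation its iterates converge in $C^r$ to a fixed point $h$ with $\|h\|_{C^r}\le C\delta$. The graph of $h$ is invariant, which gives $(R_1)$, and $g_\eps\to g$ by $(S_2)$.

Solutions on the graph are $C^1$, hence classical, so $\eps Dh\,f(x,h)=(S+\Gamma(x))h+R(x,h)$. For any solution with $\|z\|\le\rho$, the difference $\zeta=z-h(x)$ is therefore a mild solution of $\eps\zeta'=(S+\Gamma(x))\zeta+O(\delta\|\zeta\|)$. Gronwall's inequality gives
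$$\|\zeta(t)\|\le Ce^{-\kappa t/2\eps}\|\zeta(0)\|.$$
This proves the assertion on entire orbits. Further, $x'=g_\eps(x)+O(\|\zeta\|)$, and the Lipschitz constant of $g_\eps$ is bounded. If $\phi_t$ is the flow of $g_\eps$, it follows that $\phi_{-t}(x(t))$ has a limit $x_*$, and that $|x(t)-\phi_t(x_*)|\le Ce^{-\kappa t/2\eps}\|\zeta(0)\|$. This gives $(R_2)$ and the stability assertion in $(R_3)$. Finally, in the coordinates $(x,\zeta)$ the linearization at an equilibrium is block triangular. One diagonal block is $Dg_\eps$, and the other generates an exponentially decaying semigroup.
\end{proof}

\noindent{\sc Domains and graphs:} Fix a smooth bounded domain $D\subset\R^N$, $N\ge2$. If $N=2$, a subdomain is \emph{admissible} if it is obtained from $D$ by removing finitely many disjoint closed discs. If $N\ge3$, it is admissible if it is smooth and diffeomorphic to $D$.

We use the following theorem of Dal Maso and Malusa \cite{DM}. \emph{Let $\pi\ge0$ be a finite Radon measure on $D$ vanishing on sets of zero capacity. There are domains $\Omega_h$, each obtained from $D$ by removing finitely many disjoint closed balls, such that for every $f\in L^2(D)$ the solutions of $-\Delta w=f$, $w\in H_0^1(\Omega_h)$, converge weakly in $H^1_0(D)$ to the solution of $-\Delta w+\pi w=f$.} The solution operators are self-adjoint and uniformly bounded into $H_0^1(D)$, so they converge in the operator norm of $L^2(D)$.

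The $\Omega_h$ may be taken admissible also for $N\ge3$. Indeed, join the balls to $\partial D$ by disjoint smooth arcs. Arcs have zero capacity, so their removal does not change $H^1_0$. The remaining set is exhausted by smooth domains diffeomorphic to $D$, obtained by removing thin neighborhoods of the balls and arcs, and the solution operators converge along the exhaustion.

Let $V\subset\mathbb Z^2$ be a finite rectangle. A \emph{grid matrix} is an irreducible quasi-nonnegative matrix $T=[T_{ij}]_{i,j\in V}$ which is self-adjoint for some $\la\cdot,\cdot\ra_m$ and has $T_{ij}=0$ for $|i-j|>1$.

\begin{Prop}\label{dom}
Let $T$ be a grid matrix. There are $\Lambda>0$, disjoint open cubes $Q_i\subset D$ $(i\in V)$, bounded functions $\vp_i\ge0$ vanishing outside $Q_i$ with $\|\vp_i\|_2=1$, and admissible domains $\Omega_\eps$ with the following property. The Dirichlet operator $A=\Delta+\Lambda$ in $L^2(\Omega_\eps)$ has an invariant subspace $H$ with an orthonormal basis $(e_i)_{i\in V}$ such that, as $\eps\to0$,
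$$e_i\to\vp_i\ \text{ in }L^2(D),\qquad \eps^{-1}\la Ae_j,e_i\ra\to\gamma_i^{-1}T_{ij}\gamma_j,\qquad A\le-\kappa\ \text{ on }H^\perp,$$
where $\gamma_i=\int\vp_i^3$.
\end{Prop}

\begin{proof}
Place small congruent cubes $Q_i\Subset D$ in one layer, in the pattern of $V$. On $Q_i$ let $\vp_i$ be a normalized product of $N$ smooth functions of one variable, each positive inside its interval, zero at the end points and affine near them. By concentrating these functions we can give $\gamma_i$ any sufficiently large value. Make $\gamma_i^{-2}$ proportional to $m_i$, so that $\hat T_{ij}=\gamma_i^{-1}T_{ij}\gamma_j$ is symmetric.

Put $q=\Delta\vp_i/\vp_i$ on $Q_i$ and $q=1$ elsewhere. This function is bounded; let $\Lambda=\|q\|_\infty+1$. On $H_0^1(D)$ consider the forms
$$a_0(w,w')=\int_D(\nabla w\cdot\nabla w'+qww'),\qquad
a_\eps(w,w')=a_0(w,w')+\eps\int_Dpww'+\sum_F\frac1{\eps(t_F+\eps)}\int_Fww'.$$
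Here $F$ runs over all faces of the cubes, $p=\sum p_i1_{Q_i}$, and the numbers $t_F\ge0$, $p_i\in\R$ will be chosen below. Apart from the bounded term of order $\eps$, the forms $a_\eps$ increase as $\eps\downarrow0$ to the restriction of $a_0$ to functions vanishing on all faces. This restriction is nonnegative, with kernel spanned by the $\vp_i$. By monotone convergence of forms and Rellich's theorem, $|V|$ eigenvalues of $a_\eps$ tend to $0$ and the others stay above some $2\kappa$. Let $P$ be the spectral projection for the first group.

Let $\sigma_i$ be the inner normal derivative of $\vp_i$ on $\partial Q_i$. Then $a_0(\vp_i,w)=-\int_{\partial Q_i}\sigma_iw$. On each face of $Q_i$ the function $\sigma_i$ is Lipschitz, positive inside and zero on the relative boundary. Hence there are uniformly Lipschitz $\chi_i\in H_0^1(D)$ equal to $(t_F+\eps)\sigma_i$ on each face $F$ of $Q_i$ and to $0$ on all other faces. For $\psi_i=\vp_i+\eps\chi_i$ the surface terms cancel:
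\begin{equation}\label{quasi}
a_\eps(\psi_i,w)=\eps a_0(\chi_i,w)+\eps\int_Dp\psi_iw.
\end{equation}
In particular
$$\eps^{-1}a_\eps(\psi_i,\psi_j)\to p_i\delta_{ij}-\sum_{F\subset\partial Q_i\cap\partial Q_j}t_F\int_F\sigma_i\sigma_j .$$
Choose first the $t_F$ and then the $p_i$ so that this limit is $-\hat T_{ij}$.

For $w=(I-P)\psi_i$, the spectral gap and \eqref{quasi} give
$$\|w\|_{H^1}^2\le Ca_\eps(w,w)=Ca_\eps(\psi_i,w)\le C\eps\|w\|_{H^1}.$$
Thus $a_\eps(w,w)=O(\eps^2)$, $P\psi_i\to\vp_i$ in $L^2$, and $\eps^{-1}a_\eps(P\psi_i,P\psi_j)\to-\hat T_{ij}$. Orthonormalizing the $P\psi_i$, we get the assertion with $A$ replaced by the operator of the form $-a_\eps$.

This operator is $\Delta+\Lambda-\pi_\eps$, where $\pi_\eps\ge0$ is a finite measure vanishing on sets of zero capacity. For each fixed $\eps$ we approximate $(-\Delta+\pi_\eps)^{-1}$ in norm by solution operators of admissible domains. The spectral projection and the part of the operator in its range then converge in norm. It suffices to choose $\Omega_\eps$ so that both errors are at most $\eps^2$ and the gap is at least $\kappa$.
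\end{proof}

\section{The global realization of vector fields}

\begin{Ass}\label{ass}
The dimension $N\ge2$, the smooth bounded domain $D\subset\R^N$ and the constants $b,d_1,d_2>0$ are arbitrary and fixed.
\end{Ass}

Let $g$ be a smooth field on an open set $O\subset\R^n$, with $\A(g)$ compact. We call $g$ \emph{realizable} if for all $r\ge2$, $\eta>0$ and all open $U$ with $\A(g)\subset U\Subset O$ there are an admissible $\Omega$ and constants $\lambda,\mu,c>0$ such that \eqref{pp} is persistent and has a reduction $\Phi$ to a field $\tilde g$ on $U$ with
$$\|\tilde g-g\|_{C^r(U)}<\eta\qquad\text{and}\qquad\A=\Phi\big(\Inv(\tilde g,U)\big).$$

\begin{Rem}\label{usc}
By the Arzel\`a--Ascoli theorem, $\Inv(\tilde g,U)$ lies in any given neighborhood of $\A(g)$ once $\eta$ is small. So it is enough to check the definition for large $U$. Realizability is preserved by smooth changes of coordinates, and by restriction to open sets containing $\A(g)$.
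\end{Rem}

\begin{Lem}\label{transfer}
Let $F_\eps$ be realizable fields which, in suitable coordinates $(x,z)$, form for every $r$ a slow--fast family with limit $g$. Suppose that $\A(g)$ is compact and that
\begin{equation}\label{conf}
\A(F_\eps)\subset K_0\times\{|z|\le o(1)\}\quad\text{for some compact }K_0\subset O.
\end{equation}
Then $g$ is realizable.
\end{Lem}

\begin{proof}
Take open sets with $K_0\cup\A(g)\subset U\Subset U_1\Subset O$, and let $\rho$ correspond to $\overline{U_1}$. For each small $\eps$ realize $F_\eps$ on $U_1\times\{|z|<\rho\}$ by a field $\tilde F_\eps$. If the $C^{r+1}$ error is small enough in terms of $\eps$, then $(\tilde F_\eps)$ is again a slow--fast family with limit $g$ on $U_1$. By Remark \ref{usc} we may also assume that all its entire orbits lie in $U\times\{|z|<\rho/2\}$. By Lemma \ref{slow} they are exactly the lifts of the entire orbits of $g_\eps$ in $U$. Now compose the two reductions.
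\end{proof}

\noindent{\sc The construction:} We enlarge the class of realizable fields in five steps. In Steps 1--4 the fields are considered on open positive orthants, $\Gamma=0$, and $R_\eps=O(\eps)$ on bounded sets. Thus, by variation of constants, a uniform bound for entire orbits in the coordinates $(x,z)$ already implies $z=O(\eps)$.

\medskip
\noindent\emph{Step 1: patch systems.} Let $T$ be a grid matrix. Let a vector $\theta>0$ and numbers $c,\delta>0$ satisfy
\begin{equation}\label{hyp}
T\theta=\theta^2,\qquad\max\theta<\delta,\qquad s(T-\delta+c\theta)>0.
\end{equation}
Note that then $0<s(T)<\delta$. We claim that the following system is realizable:
\begin{equation}\label{patch}
u'=d_1\big(Tu-u(u+bv)\big),\qquad v'=d_2\big(Tv+v(cu-v-\delta)\big).
\end{equation}

Take $\Omega_\eps$ from Proposition \ref{dom}, $\lambda=\Lambda$ and $\mu=\Lambda-\eps\delta$. After dividing the unknowns by $\eps$ and multiplying time by $\eps$, system \eqref{pp} reads
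\begin{equation}\label{resc}
\bu'=d_1\big(\eps^{-1}A\bu-\bu(\bu+b\bv)\big),\qquad \bv'=d_2\big(\eps^{-1}A\bv+\bv(c\bu-\bv-\delta)\big).
\end{equation}
Comparison with the heat kernel of $\R^N$ gives $\|e^{tA}\|_{\infty\to\infty}\le e^{\Lambda t}$ and $\|e^A\|_{2\to\infty}\le C$. Hence $\|e_i\|_\infty\le C$, the orthogonal projection onto $H$ is uniformly bounded in $C_0(\Omega_\eps)$, and $\|e^{tA}\|\le Ce^{-\kappa t}$ on $H^\perp\cap C_0(\Omega_\eps)$. Also $\int e_ie_je_k$ tends to $\gamma_i$ if $i=j=k$, and to $0$ otherwise. Put $Eu=\sum\gamma_i^{-1}u_ie_i$ and write $(\bu,\bv)=(Eu,Ev)+z$ with $z\in(H^\perp)^2$. In the coordinates $x=(u,v)$ and $z$, \eqref{resc} is then a slow--fast family with limit \eqref{patch}.

\emph{Upper bounds.} Consider a bounded nonnegative entire solution of \eqref{resc}. Since $\eps^{-1}A\le C$, H\"older's inequality gives $(\|\bu\|_2^2)'\le C\|\bu\|_2^2-\kappa\|\bu\|_2^3$, so $\|\bu\|_2\le C$. As $\bu(t)\le e^A\bu(t-\eps/d_1)$, we get $\|\bu\|_\infty\le C$. The same argument then bounds $\bv$. Thus $z=O(\eps)$. Every sequence of such solutions with $\eps\to0$ has a subsequence whose $x$-components converge locally uniformly to a bounded nonnegative entire solution of \eqref{patch}.

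\emph{Lower bounds.} Let $\psi_1,\psi_2>0$ be the $L^2$-normalized principal eigenfunctions of $\eps^{-1}A$ and of $\eps^{-1}A-\delta+cE\theta$. Their eigenvalues $\sigma_1,\sigma_2$ are bounded, so $\|A\psi_j\|_2=O(\eps)$ and $\psi_j$ is within $O(\eps)$ of $H$ in $L^2$. Projecting onto $H$, we see that the coordinates of $\psi_1$ and $\psi_2$ accumulate only at nonnegative eigenvectors of $T$ and of $T-\delta+c\theta$. By irreducibility these are strictly positive, and $\sigma_1\to s(T)>0$, $\sigma_2\to s(T-\delta+c\theta)>0$. For any nonnegative solution, $I_1=\la\bu,\psi_1\ra$ and $I_2=\la\bv,\psi_2\ra$ satisfy
\begin{equation}\label{I}
I_j'\ge d_j(\sigma_j-p_j)I_j,\qquad p_1=\|\bu+b\bv\|_\infty,\quad p_2=\|c(E\theta-\bu)+\bv\|_\infty .
\end{equation}

There is $\kappa_1>0$ such that, for small $\eps$ and along all bounded nonnegative entire solutions, $I_1(t)\le2\kappa_1$ implies $p_1(t)<\sigma_1/2$. Otherwise, shifting time and passing to the limit, we would find a bounded nonnegative entire solution of \eqref{patch} with $u(0)=0$ and $v(0)\ne0$. But then $u\equiv0$, and $v\equiv0$ because $s(T)<\delta$.

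By \eqref{I}, $I_1$ grows exponentially while it is below $2\kappa_1$. Since $\inf I_1>0$ on each orbit in $\A$, we get $I_1\ge\kappa_1$ on $\A$. Any positive solution approaches its $\omega$-limit set, which consists of bounded nonnegative entire orbits. So for large $t$, $I_1\le\kappa_1$ implies $p_1<3\sigma_1/4$ along it, and therefore $\liminf_{t\to\infty}I_1\ge\kappa_1$.

Now consider only entire solutions with $I_1\ge\kappa_1$. If a limit of these has $v(0)=0$, then $v\equiv0$. By (a) the components of $u$ are bounded away from $0$, and the maximum principle applied to $u/\theta$ gives $u\equiv\theta$. Hence there is $\kappa_2>0$ such that $I_2(t)\le2\kappa_2$ implies $p_2(t)<\sigma_2/2$. As before, $I_2\ge\kappa_2$ on $\A$, and $\liminf I_2\ge\kappa_2$ along every positive solution.

Thus \eqref{pp} is persistent. Applying (a) to the limit orbits, we see that $\A$ satisfies \eqref{conf}. The same estimates, applied to \eqref{patch} itself, show that its attractor is compact. For large $U$, Lemma \ref{slow} now gives a reduction $\Phi$ with $\A\subset\Phi(\Inv(g_\eps,U))$.

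\emph{Positivity.} For the opposite inclusion we must show that an entire solution in $\Phi(U)$ is positive. Write $\bu=\bu^+-\bu^-$. Uniformly in time, $\bu$ is $o(1)$-close in $L^2$ to $\sum\gamma_i^{-1}u_i\vp_i$, where $\kappa\le u_i\le C$. Hence $\|\bu^-\|_2=o(1)$, and the matrix $[\la\bu^+1_{Q_i},e_j\ra]$ has a uniformly bounded inverse. At a given time $t$ we can therefore choose numbers $\alpha_i$ such that
$$w:=\sum_i\alpha_i\bu^+1_{Q_i}-\bu^-\in H^\perp,\qquad |\alpha_i|+\|w\|_2\le C\|\bu^-\|_2 .$$
For small $\eps$ we have $|\alpha_i|\le1$, so $\bu(t)\ge w$. Regard the first equation of \eqref{resc} as linear, with the bounded potential $-\bu-b\bv$. Its evolution operator $\mathcal U$ from $t$ to $t+\eps t_0$ preserves order, and for fixed $t_0$ it differs from $e^{d_1t_0A}$ by $O(\eps)$ in the operator norm of $L^2$. Consequently
$$\|\bu^-(t+\eps t_0)\|_2\le\|\mathcal Uw\|_2\le C\big(e^{-d_1\kappa t_0}+O(\eps)\big)\|\bu^-(t)\|_2\le\tfrac12\|\bu^-(t)\|_2,$$
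if first $t_0$ is large and then $\eps$ is small. Taking the supremum over $t\in\R$ gives $\bu^-=0$, and likewise $\bv^-=0$. Both norms stay away from zero because $U$ is relatively compact in the open orthant. So the orbit lies in $\A$, and the claim is proved.

\medskip
\noindent\emph{Step 2: separating the motion of the two species.} Let $V=\{(k,l):0\le k\le n,\ 1\le l\le2n\}$, where $k$ numbers the rows. Put
$$\Sigma_j=\{(0,2j-1)\}\cup\{(k,2j):0\le k\le n\},\qquad\Sigma=\Sigma_1\cup\dots\cup\Sigma_n .$$
Thus $\Sigma$ is a comb, made of row $0$ and the even columns. Let $\theta^0=1$ on $\Sigma$ and $\theta^0=1/2$ elsewhere. Take weights $m>0$ on $V$ and two quasi-nonnegative matrices, self-adjoint for $\la\cdot,\cdot\ra_m$:
\begin{itemize}
\item $L$ on $V$, with $L\mathbf 1=0$, whose off-diagonal entries are positive exactly for neighbors within one of the rows $1,\dots,n$;
\item $M$ on $\Sigma$, with $s(M)>0$, whose off-diagonal entries are positive exactly for neighbors in $\Sigma$.
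\end{itemize}
Each edge of $L$ joins $\Sigma$ to its complement. The matrix $G=(\theta^0-L)^{-1}\theta^0$ is nonnegative, with a positive diagonal. Vectors and matrices on subsets of $V$ are extended by zero. We claim that
\begin{equation}\label{site}
y'=My-y\,Gy,\qquad y\in(0,\infty)^\Sigma,
\end{equation}
is realizable. Its attractor is compact by Lemma \ref{log}.

Write $M=L'+\varrho$, where $L'\mathbf 1=0$ and $\varrho$ is diagonal. For small $\eps$ put
$$\delta=c+1=\eps^{-2},\qquad\theta_i=\theta_i^0+\eps^2(\eps\varrho_i-L_{ii}),\qquad Tu=\theta\,(L+\eps L')(u/\theta)+\theta u .$$
Then $T$ is a grid matrix with weights $m/\theta^2$, $T\theta=\theta^2$ and $\max\theta<\delta$. The matrix $T-\delta+c\theta$ is conjugate to $L+\eps L'+\eps^{-2}(\theta-1)$, whose $\Sigma\times\Sigma$ block is $\eps M$. So \eqref{hyp} holds and \eqref{patch} is realizable. Substitute
$$u=\theta\Big(1-\frac{\eps w}c\Big),\qquad v=\frac{\eps\theta}{bc}(y+\eps^2q),\qquad w\in\R^V,\ y\in\R^\Sigma,\ q\in\R^{V\setminus\Sigma},$$
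and multiply time by $d_2\eps$, which only changes $\tau$. With $d=d_1/d_2$, system \eqref{patch} becomes
\begin{align}
y_i'&=(My)_i+\eps(Lq)_i-\theta_iy_i\Big(w_i+\frac{y_i}{bc}\Big),&&i\in\Sigma,\label{y}\\
\eps^3q_i'&=(Ly)_i-\frac{q_i}2-\eps^3\theta_iq_i\Big(w_i+\frac{\eps^2q_i}{bc}\Big),&&i\notin\Sigma,\label{q}\\
\eps w'&=d\Big[(L+\eps L')w-\theta\Big(1-\frac{\eps w}c\Big)(w-y-\eps^2q)\Big].\label{w}
\end{align}
For $z_1=w-Gy$ and $z_2=q-2(Ly)|_{V\setminus\Sigma}$ we get, on bounded sets and together with all derivatives,
$$\eps z_1'=d(L-\theta^0)z_1+O(\eps),\qquad\eps z_2'=-\tfrac12\eps^{-2}z_2+O(\eps).$$
If $y$ is in a compact subset of the orthant and $z$ is small, then $u,v>0$. So this is a slow--fast family with limit \eqref{site}.

To check \eqref{conf}, take an orbit in the attractor of \eqref{patch} and let $y_*=\sup_{i,t}y_i(t)$. The factor $1-\eps w/c$ has a positive infimum on this orbit. The maximum principle in \eqref{w}, \eqref{q} and again \eqref{w} gives, in turn, $w\ge0$, $q\le Cy_*$ and $w\le y_*$. In particular $y_i'\le Cy_*$.

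Choose $i$ and $t_0$ with $y_i(t_0)\ge y_*/2$. Then $y_i\ge y_*/4$ on $[t_0-2t_1,t_0]$, where $t_1>0$ depends neither on $\eps$ nor on the orbit. On this interval $\eps w_i'\ge\kappa y_*-Cw_i$ whenever $w_i\le c/(2\eps)$. Hence $w_i\ge\kappa\min\{y_*,c/\eps\}$ on $[t_0-t_1,t_0]$, and there \eqref{y} gives
$$y_i'\le\big(C-\kappa\min\{y_*,c/\eps\}\big)y_* .$$
Since $0\le y_i\le y_*$, this forces $\min\{y_*,c/\eps\}\le C$, that is, $y_*\le C$. So the orbit is uniformly bounded and $z=O(\eps)$. Finally, if $\psi$ is the positive eigenvector of $M$ and $I=\la y,\psi\ra_m$, then \eqref{y} gives $I'\ge(s(M)/2-CI)I$. Thus $I\ge\kappa$, and (a) yields \eqref{conf}. Lemma \ref{transfer} proves the claim.

\medskip
\noindent\emph{Step 3: arbitrary competition.} Let $J$ be an irreducible, tridiagonal, quasi-nonnegative $n\times n$ matrix with $s(J)>0$, and let $B\ge0$ have a positive diagonal. We claim that
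\begin{equation}\label{comp}
Y'=JY-Y\,BY
\end{equation}
is realizable. Rescaling the $Y_j$, we may assume that $J$ is symmetric. Let $\psi$ be its positive eigenvector.

Suppose first that all $B_{kj}>0$. For small $\alpha>0$ put $\omega_i=\alpha$ on $\Sigma$, except that $\omega_{(j,2j)}=1-(n+1)\alpha$ for $j=1,\dots,n$. Then $\omega$ has sum $1$ on each $\Sigma_j$. Define $m_i=\alpha$ and $\phi_i=1$ on row $0$, and
$$m_i=\frac{a^2B_{kj}^2}{\omega_i},\qquad\phi_i=\frac{\omega_i}{aB_{kj}}\qquad\text{for }i=(k,2j),\ k\ge1 .$$
Take $a>0$ so small that $\sum_jm_{(k,2j)}<a$ for every $k\ge1$. Then choose the remaining weights so that $\theta^0m$ has sum $a$ on each of these rows. Since $m_i\phi_i^2=\omega_i$, the vectors $\phi^j=\phi1_{\Sigma_j}$ are orthonormal. Note also that $m_i\phi_i=aB_{kj}$ for $i=(k,2j)$, $k\ge1$.

Fix $L$ as in Step 2 and let $G_\eps=(\theta^0-\eps^{-1}L)^{-1}\theta^0$. As $\eps\to0$, $G_\eps$ tends to the matrix $G_0$ which is the identity on row $0$ and averages over each other row with weights $\theta^0m$. Thus $G_0\phi^l=B_{kl}$ on row $k\ge1$, and
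\begin{equation}\label{Ba}
B^\alpha_{jl}:=\la(\phi^j)^2,G_0\phi^l\ra_m=\sum_{k=1}^n\omega_{(k,2j)}B_{kl}+2\alpha\delta_{jl}\ \longrightarrow\ B_{jl}\qquad(\alpha\to0).
\end{equation}

Let $M_0$ be a self-adjoint matrix on $\Sigma$ whose off-diagonal entries are positive for neighbors within one $\Sigma_j$, and zero otherwise. Choose its diagonal so that $M_0\phi^j=0$ for all $j$. By the Perron--Frobenius theorem, $M_0$ is negative definite on the orthogonal complement of the $\phi^j$. Let $M_1$ be self-adjoint, with off-diagonal entries only for the pairs $(0,2j)$, $(0,2j+1)$, chosen so that $\la M_1\phi^j,\phi^{j+1}\ra_m=J_{j,j+1}$. Choose its diagonal so that $M_1\hat\psi=s(J)\hat\psi$, where $\hat\psi=\sum\psi_j\phi^j$. Then $\la M_1\phi^l,\phi^j\ra_m=J_{jl}$ for all $j,l$, because these two matrices agree off the diagonal and on the vector $\psi$.

By Step 2, the system $y'=(\eps^{-1}M_0+M_1)y-y\,G_\eps y$ is realizable. Write $y=\sum Y_j\phi^j+z$ with $z$ orthogonal to the $\phi^j$. We obtain a slow--fast family with limit $Y'=JY-Y\,B^\alpha Y$. Lemma \ref{log} applies with $\hat\psi$ and $s(J)$, uniformly in $\eps$. Together with (a), applied to limit orbits, it gives \eqref{conf}. So the limit system is realizable. By \eqref{Ba}, every $B\ge0$ with a positive diagonal is a limit of matrices obtained in this way. One more application of Lemmas \ref{log} and \ref{transfer} proves the claim.

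\medskip
\noindent\emph{Step 4: immigration.} Let $a_j>0$ and $B\ge0$, and for each $j$ let $B_{jj}>0$ or $r_j<0$. Then
\begin{equation}\label{imm}
Y_j'=a_j+Y_j\big(r_j-(BY)_j\big),\qquad j=1,\dots,n,
\end{equation}
is realizable. To see this consider, with $Y_0=X_{n+1}=0$,
\begin{align*}
X_j'&=X_j(\eps^{-1}-X_j)+\eps(Y_{j-1}+Y_j),\\
Y_j'&=\eps a_jX_j+\eps^2X_{j+1}+Y_j\big(r_j-(BY)_j-\eps Y_j\big).
\end{align*}
In the order $X_1,Y_1,X_2,Y_2,\dots$ this system has the form \eqref{comp}. With $z_j=X_j-\eps^{-1}$ it is a slow--fast family with limit \eqref{imm}.

Let $Y_*=\sup_{j,t}Y_j(t)$ on an orbit in its attractor. The maximum principle gives $0\le z_j\le2\eps^2Y_*$, and then $Y_*(B_{jj}Y_*-r_j)\le C+C\eps^3Y_*$ for some $j$. Hence $Y_*\le C$. Now $Y_j'\ge a_j-CY_j$ gives $Y_j\ge\kappa$. The same bounds hold for \eqref{imm}, so Lemma \ref{transfer} applies.

\medskip
\noindent\emph{Step 5: arbitrary decay rates.} We claim that for any smooth functions $F_i>0$ on $[0,1]^n$ the field
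\begin{equation}\label{decay}
x_i'=1-x_i\big(1+F_i(x)\big),\qquad x\in(0,1)^n,
\end{equation}
is realizable. Let $\ell_k$ be finitely many linear forms with nonnegative coefficients, and let $\alpha_{ik},\beta_{ik}\ge0$, $r_i\in\R$. The system
\begin{gather*}
x_i'=1-x_i(1+Z_i),\qquad\eps\xi_k'=1-\xi_k\big(1+\ell_k(x)\big),\qquad\eps\zeta_k'=1-\zeta_k(1+\xi_k),\\
\eps Z_i'=1+Z_i\Big(r_i-\sum_k(\alpha_{ik}\xi_k+\beta_{ik}\zeta_k)-Z_i\Big)
\end{gather*}
has the form \eqref{imm}. Let $\vartheta\colon\R\to(0,\infty)$ be the inverse of $Z\mapsto Z-1/Z$. For frozen $x$ the fast equations have the positive equilibrium
$$\bar\xi_k=\frac1{1+\ell_k},\qquad\bar\zeta_k=1-\frac1{2+\ell_k},\qquad\bar Z_i=\vartheta(p_i),\quad p_i=r_i-\sum_k(\alpha_{ik}\bar\xi_k+\beta_{ik}\bar\zeta_k).$$
Their Jacobian $\Gamma(x)$ at this equilibrium is triangular with a negative diagonal, so $(S_1)$ holds with $S_\eps=0$. Put $z=\eps^{-1/2}(\xi-\bar\xi,\zeta-\bar\zeta,Z-\bar Z)$. Then $\eps z'=\Gamma(x)z+O(\eps^{1/2})$, and we have a slow--fast family with limit \eqref{decay}, where $F_i=\vartheta(p_i)$.

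On the attractor the maximum principle gives $x,\xi,\zeta\le1$, then $\kappa\le Z\le C$, and then $\kappa\le x\le1-\kappa$. Each deviation $e$ of a fast variable from its equilibrium value satisfies $\eps e'=-a(t)e+f(t)$ with $a\ge\kappa$. Here $|f|$ is at most $C\eps$ plus a constant times the preceding deviations. For $Z$ this follows from $1+Z(p-Z)=-(Z-\bar Z)(Z+1/\bar Z)$. So, successively, all deviations are $O(\eps)$. Thus \eqref{conf} holds and the limit is realizable.

The $p_i$ can be arbitrary elements of the linear span $\mathcal P$ of the functions $(1+a\cdot x)^{-1}$, $a\ge0$: the $\bar\xi_k$ supply the negative coefficients and the $\bar\zeta_k$ the positive ones. The closure of $\mathcal P$ in $C^\infty([0,1]^n)$ contains the derivatives of $(1+a\cdot x)^{-1}$ with respect to $a$ at $a=0$. These are nonzero multiples of all monomials, so $\mathcal P$ is dense. Given $F_i$, let $p_i\to F_i-1/F_i$. The attractors of the corresponding fields stay in a fixed cube $[\kappa,1-\kappa]^n$, and Lemma \ref{transfer} proves the claim.

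\medskip
\noindent\emph{Conclusion.} Let $\mathbb B$ be the closed unit ball of $\R^n$. A field $g$ on $\mathbb B$ is \emph{inward} if $g(x)\cdot x<0$ for $|x|=1$.

\begin{Th}\label{main}
Let Assumption \ref{ass} hold. Let $n\ge1$, $r\ge2$, $\eta>0$, and let $g$ be a smooth inward field on $\mathbb B\subset\R^n$. There are an admissible domain $\Omega\subset D$, constants $\lambda,\mu,c,\tau>0$, an inward field $\tilde g$ with $\|\tilde g-g\|_{C^r(\mathbb B)}<\eta$, and a $C^r$ embedding $\Phi\colon\mathbb B\to C_0(\Omega)^2$ with the following properties.
\begin{enumerate}
\item \emph{(Invariance)} If $x'=\tilde g(x)$, then $\Phi(x(\tau t))$ solves \eqref{pp}.
\item \emph{(Asymptotic completeness)} For every positive solution $(u,v)$ of \eqref{pp} there is a solution $x$ of $x'=\tilde g(x)$, defined for large times, such that $\|(u,v)(t)-\Phi(x(\tau t))\|_\infty\to0$ as $t\to\infty$.
\item \emph{(Attractor)} $\A=\Phi(\Inv(\tilde g,\mathbb B))$. In particular $\Phi$ is a bijection from the zeros of $\tilde g$ onto the coexistence states.
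\item \emph{(Stability)} Hyperbolic zeros of $\tilde g$ give hyperbolic coexistence states of the same Morse index. Asymptotically stable compact invariant sets of $\tilde g$ give asymptotically stable sets of \eqref{pp}.
\end{enumerate}
\end{Th}

\begin{proof}
Extend $g$ to a slightly larger ball so that $g(x)\cdot x<0$ for $|x|\ge1$. Transport it by $x\mapsto x^0+\rho x$, where $x^0=(\frac12,\dots,\frac12)$ and $\rho$ is small. In the collar outside $x^0+\rho\mathbb B$, join it by a convex combination to the field $-2(x-x^0)$.

The resulting field $\hat g$ on $[0,1]^n$ has the form \eqref{decay}. Indeed, $F_i=(1-\hat g_i)/x_i-1$ equals $1$ outside the larger ball and $1+O(\rho)$ inside it. The radial component of $\hat g$ is negative for $|x-x^0|\ge\rho$, so $\A(\hat g)$ lies in the interior of $x^0+\rho\mathbb B$. By Step 5 and Remark \ref{usc}, $g$ is realizable on a neighborhood of $\mathbb B$.

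Realize it on an open set $U\supset\mathbb B$, with an error so small that $\tilde g$ is inward and $\Inv(\tilde g,U)$ is a compact subset of the interior of $\mathbb B$. Then (1), (3) and (4) hold by definition, and (2) follows from persistence and $(R_2)$.
\end{proof}

If $g$ is structurally stable and $\eta$ is small, the flow on $\A$ is therefore topologically equivalent to the flow of $g$ itself on $\Inv(g,\mathbb B)$.

\section{Coexistence states and the degree}

We can now say exactly which configurations of hyperbolic coexistence states occur.

\begin{Th}\label{degree}
Let Assumption \ref{ass} hold, and let $\nu_1,\dots,\nu_k$, $k\ge1$, be nonnegative integers. The following conditions are equivalent:
\begin{enumerate}
\item for some admissible $\Omega$ and some $\lambda,\mu\in\R$, $c>0$, system \eqref{pp} has exactly $k$ coexistence states, all hyperbolic, with Morse indices $\nu_1,\dots,\nu_k$;
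\item $(-1)^{\nu_1}+\dots+(-1)^{\nu_k}=1$.
\end{enumerate}
\end{Th}

\begin{proof}
The implication (1)$\Rightarrow$(2) is the classical index count \cite{D}, which we recall. The total fixed point index of the nonnegative steady states relative to the cone is $1$, and a hyperbolic coexistence state contributes $(-1)^{\nu_j}$. It remains to see that the other states contribute nothing.

Let $\lambda_1(q)$ be the principal Dirichlet eigenvalue of $-\Delta+q$. Let $\theta_a$ be the maximal nonnegative solution of $-\Delta\theta=\theta(a-\theta)$ vanishing on $\partial\Omega$. A coexistence state satisfies $u\le\theta_\lambda$ and $v\ge\theta_\mu$, so
$$\lambda=\lambda_1(u+bv)>\lambda_1(b\theta_\mu)\ge\lambda_1(0),\qquad\mu=\lambda_1(v-cu)>\lambda_1(-c\theta_\lambda).$$
Thus at each of the remaining states $(0,0)$, $(\theta_\lambda,0)$, $(0,\theta_\mu)$ some absent species has a positive growth rate. Such a state is isolated in the cone. Adding a positive source to the equation of that species leaves no nonnegative solution near it, so its index is $0$.

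Now assume (2). Then for some $l$ the list has $l$ even and $l-1$ odd entries. Order them so that the parities alternate, starting with an even one. Put $p(x)=-(x-1)\cdots(x-k)$, so that $p'(j)>0$ exactly when $\nu_j$ is odd. Choose bounded smooth real functions $a_1,\dots,a_q$, nonzero at $1,\dots,k$, such that exactly $\lfloor\nu_j/2\rfloor$ of them are positive at $j$. On $\R\times\mathbb C^q$ consider
$$x'=p(x),\qquad z_s'=\big(a_s(x)+\mathrm i-|z_s|^2\big)z_s,\quad s=1,\dots,q.$$
This field points into every sufficiently large ball. Its only zeros are the points $(j,0)$, and they are hyperbolic with Morse indices $\nu_j$. These properties persist under $C^1$-small perturbations on such a ball. After rescaling the ball, Theorem \ref{main} gives (1).
\end{proof}

\begin{Ex}
(i) Take $n=1$ and an inward field with $2l-1$ zeros, all simple. Then $\A$ is an arc carrying $l$ stable coexistence states separated by $l-1$ saddles (a point if $l=1$), and every positive solution converges to one of these states.

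(ii) Take $k=1$ in Theorem \ref{degree}. The coexistence state is unique, and its Morse index is any prescribed even number.

(iii) Even a unique and linearly stable coexistence state need not govern the evolution. Embed a closed manifold carrying an Anosov flow in the interior of $\mathbb B$, with codimension at least $2$. Extend the field to a tubular neighborhood so that normal directions contract. Prescribe a hyperbolic sink elsewhere and an inward field near $\partial\mathbb B$. The remaining region is connected, and the degree on its boundary is zero. By Hopf's extension theorem the field extends over it without zeros. Hyperbolic attractors persist under $C^1$-small perturbations. Hence Theorem \ref{main} gives a system \eqref{pp} with exactly one coexistence state, which is linearly stable, and with an attracting set of positive solutions on which the flow is topologically equivalent to the Anosov flow.
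\end{Ex}

\begin{Rem}
Equal diffusion rates are allowed throughout. The restriction $N\ge2$ is necessary by \cite{LP}. The constant $c$ is large and depends on $g$. For $N\ge3$ the domain may be taken diffeomorphic to a ball, while for $N=2$ it has holes. Our arguments do not decide what happens on convex domains, or on simply connected planar ones.
\end{Rem}

\end{document}
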